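\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tO}{\tilde O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Br\'ezis--Nirenberg problem in dimension three]{The Br\'ezis--Nirenberg problem in dimension three: infinitely many solutions without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{}
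\footnote{AMS Subject Classifications: 35J61, 35B33, 35B44.}
\footnote{Key words: critical exponent, nodal bubbles, convex domain, infinitely many solutions.}

\begin{quote}
\footnotesize {\bf Abstract.}
We prove that the problem
\[
-\Delta u=u^5+\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\p\Omega
\]
has infinitely many sign-changing solutions in every smooth bounded convex domain $\Omega\subset\R^3$, for every $\lambda>0$ which is not a Dirichlet eigenvalue. The same holds in any smooth bounded domain with a locally longest or locally shortest chord. No symmetry or genericity of the domain is assumed. The solutions are long chains of nodal bubbles which behave like parallel dipoles.
\end{quote}

\section{Introduction}

We study the problem
\begin{equation}\label{P}
\begin{cases}
-\Delta u=u^5+\lambda u&\text{in }\Omega,\\
u=0&\text{on }\p\Omega,
\end{cases}
\end{equation}
where $\Omega$ is a smooth bounded domain in $\R^3$ and $\lambda>0$. Its solutions are the critical points in $H_0^1(\Omega)$ of
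\[
I(u)=\frac12\int_\Omega\bigl(|\nabla u|^2-\lambda u^2\bigr)-\frac16\int_\Omega u^6 .
\]
Problem \eqref{P} is the case $N=3$, $\alpha=1$ of
\begin{equation}\label{PN}
(-\Delta)^\alpha u=|u|^{\frac{4\alpha}{N-2\alpha}}u+\lambda u\ \text{ in }\Omega\subset\R^N,\qquad u=0\ \text{ on }\p\Omega,
\end{equation}
whose study goes back to Br\'ezis and Nirenberg \cite{BN}. A basic question is whether \eqref{PN} has infinitely many solutions, as its subcritical counterpart does. Devillanova and Solimini \cite{DS} proved this for $\alpha=1$ and $N\ge7$. Yan, Yang and Yu \cite{YYY}, and Choi and Seok \cite{CS}, proved it for $0<\alpha<1$ and $N>6\alpha$. These results rest on the compactness of bounded sequences of solutions of nearby subcritical problems, which is a high-dimensional phenomenon. For $\alpha=1$ and $N\ge4$, see also \cite{CW}, and \cite{FJ} for symmetric domains.

In dimension three, even the existence of one solution is delicate. Let $\lambda_1$ be the first Dirichlet eigenvalue of $-\Delta$. In a strictly star-shaped domain, \eqref{P} has no positive solution for small $\lambda$, and in a ball it has no nontrivial radial solution for $\lambda\le\lambda_1/4$; see \cite{BN}. Whether the ball carries any nontrivial solution in this range was the first problem in the list of Br\'ezis \cite{B}. Sun, Wei and Yang \cite{SWY} settled it by constructing infinitely many solutions in the ball for every $\lambda>0$. Their construction takes place in a thin sector and is completed by odd reflections. They asked whether the same conclusion holds in every strictly star-shaped domain, and called this the generalized Br\'ezis open problem. According to the account in \cite{HLWW}, their method was later extended to domains with less symmetry when $\lambda$ is small, and Cheikh Ali and Premoselli found least energy solutions in general domains for $\lambda$ in a left neighborhood of each eigenvalue.

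Our main result answers the question of \cite{SWY} for all convex domains, outside the spectrum.

\begin{Theorem}\label{thm1}
Let $\Omega\subset\R^3$ be a smooth bounded convex domain. Suppose that $\lambda>0$ is not a Dirichlet eigenvalue of $-\Delta$ in $\Omega$. Then \eqref{P} has a sequence of sign-changing solutions whose energies tend to $+\infty$. In particular, this holds for every $\lambda\in(0,\lambda_1)$.
\end{Theorem}

Convexity is used only to find a suitable segment. A \emph{chord} of $\Omega$ is a pair $(a,b)$ of distinct boundary points such that the open segment between them lies in $\Omega$ and is transversal to $\p\Omega$ at both ends. Chords form an open subset of $\p\Omega\times\p\Omega$. Put $\ell=|a-b|$. We assume:
\begin{itemize}
\item[(H)] There is a nonempty compact set $\mathcal C$ of chords such that the maximum, or the minimum, of $\ell$ on $\mathcal C$ is attained only at interior points of $\mathcal C$. We denote this value by $\ell_*$.
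\end{itemize}
A convex domain satisfies (H), with $\mathcal C$ a neighborhood of the set of diameters. So does every domain with disconnected boundary, with $\mathcal C$ a neighborhood of the shortest segments joining different components of $\p\Omega$. Hence Theorem~\ref{thm1} follows from the next result.

\begin{Theorem}\label{thm2}
Let $\Omega\subset\R^3$ be a smooth bounded domain satisfying {\rm(H)}, and suppose that $\lambda>0$ is not a Dirichlet eigenvalue. There are constants $E_0,E_1>0$, independent of $\Omega$ and $\lambda$, with the following property. For at least one of any two consecutive large integers $k$, problem \eqref{P} has a sign-changing solution $u_k$, and
\[
I(u_k)=kE_0-\bigl(E_1+o(1)\bigr)\lambda^3\ell_*^6\,k^{-5}.
\]
Up to a remainder which tends to zero uniformly, $u_k$ is a sum of $k$ nodal bubbles of size comparable to $k^{-3}$, placed along a chord with spacing $(1+o(1))\ell_*/k$.
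\end{Theorem}

The case where $\lambda$ is an eigenvalue, and the case of star-shaped domains which fail (H), are not settled here.

Two ideas are borrowed at the outset. We use the number of bubbles as the large parameter, as Wei and Yan did in \cite{WY}. Following \cite{SWY}, we take a nondegenerate nodal solution in $\R^3$ and invert it at one of its zeros. The resulting bubble decays like a dipole. We line up $k$ such bubbles along a chord, all pointing along it. The term $\lambda u$ makes them grow, their mutual repulsion stops the growth, and the boundary holds the two ends of the chain.

Without symmetry, every bubble can move in the whole conformal group. In particular, it can acquire a monopole charge, which has a long range. This leads to three difficulties. First, the Hessian of the infinite chain is singular at one frequency $\theta_*$, so the finite chain has a spectral gap of order only $1/k$. Second, the ends of the chain produce an error of at least the same order. We overcome this by proving that $\theta_*$ is a simple zero and that $\theta_*<\pi/2$. The latter fact implies that no three nearly singular modes interact. Third, neither the chord nor the inversion point need be nondegenerate. We therefore find the critical point by Wa\.zewski's retraction argument. The avoidance of resonances by a choice of parameter appears in other concentration problems, see \cite{MM}, and discrete Fourier analysis of rings of peaks is used in \cite{DWY,MW}.

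The plan is as follows. Section~2 describes the bubbles and their parameters. In Section~3 we reduce \eqref{P} to a finite-dimensional problem and expand the reduced energy. Section~4 analyzes the energy of the chain. Theorem~\ref{thm2} is proved in Section~5. Appendix~A contains the estimates for the Green function, and Appendix~B those for the symbol of the Hessian.

We write $x=(x^1,x')\in\R\times\R^2$ and $\zeta_3=\sum_{n\ge1}n^{-3}$. Constants $c,C>0$, and those in $O(\cdot)$, are independent of $k$ and of the configuration. Both $A\lesssim B$ and $A=\tO(B)$ mean $|A|\le C(\log k)^CB$. We fix
\[
\nu=k^{-9/10},\qquad \rho=k^{-3/4}.
\]

\section{Preliminaries}

For a M\"obius map $g$ and a conformal Killing field $X$ of $\R^3$, set
\[
g^*v=|\det g'|^{1/6}\,v\circ g,\qquad A_Xv=X\cdot\nabla v+\tfrac16(\dv X)v .
\]
We use the following result of Musso and Wei \cite{MW}, which concerns the solutions constructed in \cite{DMPP}.

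\begin{Theorem}[\cite{MW}]\label{thmMW}
There is a sign-changing solution $W\in D^{1,2}(\R^3)$ of $-\Delta W=W^5$ such that every solution $\phi\in D^{1,2}(\R^3)$ of $-\Delta\phi=5W^4\phi$ has the form $A_XW$, with $X$ a conformal Killing field.
\end{Theorem}

Fix such a $W$ and let $E_0=\frac13\int W^6$. By elliptic regularity, $W$ is real analytic and its Kelvin transform is smooth. Replacing $W$ by some $g^*W$, we may assume $\lim_{|x|\to\infty}|x|W(x)\ne0$. Then $Z=\{W=0\}$ is compact. The analytic surface $\Sigma=\{z\in Z:\nabla W(z)\neq0\}$ is nonempty by Hopf's lemma. For $z$ in a bounded set, consider the solutions
\begin{equation}\label{Wz}
W_z(y)=\frac1{|y|}W\Bigl(z+\frac y{|y|^2}\Bigr)=\frac{W(z)}{|y|}+\frac{\nabla W(z)\cdot y}{|y|^3}+O(|y|^{-3}).
\end{equation}
They are smooth in $(y,z)$, and the expansion may be differentiated. Green's formula gives
\begin{equation}\label{mom0}
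\int W_z^5=4\pi W(z),\qquad \int y\,W_z^5=4\pi\nabla W(z).
\end{equation}
Define
\[
\Theta(z)=-\frac1{8\pi}\iint|y-\tilde y|\,W_z^5(y)W_z^5(\tilde y)\,dy\,d\tilde y,\qquad
\kappa(z)=\frac{\Theta(z)}{|\nabla W(z)|^{4/3}} .
\]
The function $\Theta$ is smooth, since all $z$-derivatives of $W_z^5$ are $O((1+|y|)^{-5})$.

\begin{Lemma}\label{lemk}
The function $\kappa$ attains a positive minimum $\kappa_0$ on $\Sigma$. For small $s>0$, the set $\Lambda_s=\{z\in\Sigma:\kappa\le\kappa_0+s\}$ is a compact surface with boundary $\{\kappa=\kappa_0+s\}$, possibly empty, and $|\nabla_\Sigma\kappa|\ge s$ on $\p\Lambda_s$.
\end{Lemma}

\begin{proof}
Let $z\in Z$. Since $\int W_z^5=0$ and $-|y|/8\pi$ is the fundamental solution of $\Delta^2$,
\[
\Theta(z)=\int W_z^2=\int\frac{W(y)^2}{|y-z|^4}\,dy=\frac12\int\frac{\Delta(W^2)(y)}{|y-z|^2}\,dy .
\]
Thus $\Theta\ge c$ on $Z$, and the sublevel sets of $\kappa|_\Sigma$ are compact. The last integral is analytic in $z\in\R^3$. Indeed, it is the trace of a harmonic function in $\R^4_+$ whose Neumann datum is a multiple of $\Delta(W^2)$, so the Cauchy--Kovalevskaya theorem and reflection apply. Hence $\kappa|_\Sigma$ is analytic. The \L ojasiewicz inequality \cite{L} gives $|\nabla_\Sigma\kappa|\ge c(\kappa-\kappa_0)^\vartheta$, with $\vartheta<1$, near the set of minima. The lemma follows.
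\end{proof}

We now describe the parameters of the construction. They are of three kinds.

\smallskip
\noindent{\it The chord.} Let $\mathcal B$ be the compact set of triples $(a,b,\mathcal O)$ with $(a,b)\in\mathcal C$, $|\ell-\ell_*|\le\nu^2$, $\mathcal O\in SO(3)$ and $\mathcal Oe_1=(b-a)/\ell$. For large $k$ these chords stay away from $\p\mathcal C$. Since $\ell-\ell_*$ does not change sign on $\mathcal C$, they satisfy $|\nabla\ell|^2\le C|\ell-\ell_*|$. So they make an angle $O(\nu)$ with the normals of $\p\Omega$ at both ends.

Given a point of $\mathcal B$, we replace $u$ by $(\ell/k)^{1/2}u(a+(\ell/k)\mathcal Ox)$. This preserves the energy and sends the chord to the segment from $0$ to $ke_1$. The domain becomes $\tilde\Omega$, and $\lambda$ becomes $\e$. We work in these variables, with
\[
\e=\frac{\lambda\ell^2}{k^2},\qquad \delta=\Bigl(\frac{\kappa_0\,\e}{24\pi\zeta_3}\Bigr)^{3/2}.
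\]

\noindent{\it The multipoles.} The $i$-th bubble, $1\le i\le k$, has a center $x_i$, a charge $q_i\in\R$ and a dipole moment $d_i\in\R^3$. We write
\[
x_i=(i-\tfrac12)e_1+v_i,\qquad v_i=(\xi_i,\eta_i),\qquad d_i=(1+\alpha_i,t_i),
\]
with $\eta_i,t_i\in\R^2$, and we require $\eta_1=\eta_k=0$. Extend these sequences to $i\in\Z$ with period $2k$, so that $q,t,\xi$ are odd and $\alpha,\eta$ are even under $i\mapsto1-i$. Put
\[
\sigma_i=v_{i+1}-v_i,\qquad w=(q,\alpha,t,\sigma).
\]
Then $w$ determines the sequences. Let $\cX$ be the vector space of all such $w$, with $\|w\|_2^2=\frac12\sum_{i=1}^{2k}|w_i|^2$. We always assume $\|w\|_\infty\lesssim\rho$. If $D_i=\min(i-\frac12,k-i+\frac12)$, then
\begin{equation}\label{vi}
|v_i|\le CD_i\|w\|_\infty,\qquad |v_i-v_j|\le|i-j|\,\|w\|_\infty .
\end{equation}

\noindent{\it The labels.} Let $\mathbf n=\nabla W/|\nabla W|$. Each bubble carries a label $(\bar z_i,\bar R_i)$ in the compact manifold
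\[
\mathcal L=\{(\bar z,\bar R)\in\Lambda_{\nu/k}\times SO(3):\bar R\,\mathbf n(\bar z)=e_1\},
\]
which is a circle bundle over $\Lambda_{\nu/k}$.

\smallskip
By the implicit function theorem, there are $\mu_i>0$ and a point $z_i$ near $\bar z_i$, on the normal line to $\Sigma$, such that $\mu_i^{1/2}W(z_i)=\delta q_i$ and $\mu_i^{3/2}|\nabla W(z_i)|=\delta|d_i|$. Here $c\e\le\mu_i\le C\e$, and $z_i-\bar z_i$ is $O(\e)$ together with its first derivatives in $q_i$, $d_i$ and the label. Let $R_i=R'\bar R_iR''$, where $R''$ and $R'$ are the shortest rotations taking $\mathbf n(z_i)$ to $\mathbf n(\bar z_i)$ and $e_1$ to $d_i/|d_i|$. Define
\[
W_i(x)=\mu_i^{-1/2}W_{z_i}\Bigl(\frac{R_i^{-1}(x-x_i)}{\mu_i}\Bigr)=g_i^*W,\qquad
g_i(x)=z_i+\mu_i\frac{R_i^{-1}(x-x_i)}{|x-x_i|^2}.
\]
By \eqref{mom0},
\begin{equation}\label{mom}
\int W_i^5=4\pi\delta q_i,\qquad\int(x-x_i)W_i^5=4\pi\delta d_i .
\end{equation}

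A tangent vector $\varpi$ to the parameter space moves $g_i$ by a conformal Killing field $X_i$. Thus $\p_\varpi W_i=A_iW_i$, where $A_i=A_{X_i}$. (If $\varpi$ moves the chord, this is read in the original variables.) We note that
\begin{equation}\label{onto}
\text{every $k$-tuple $(X_1,\dots,X_k)$ arises from some $\varpi$.}
\end{equation}
Indeed, $(x_i,\mu_i,R_i,z_i)$ are local coordinates on the M\"obius group. For a fixed chord they can be varied freely, except for the constraint $\eta_1=\eta_k=0$. The four missing directions are supplied by moving $a$ and $b$, since the chord is transversal to $\p\Omega$.

Let $r_i=\e+|x-x_i|$. Suppose that $\varpi$ fixes the chord and the centers, and let $|\varpi_i|$ be the length of its component in $q_i$, $d_i$ and the $i$-th label. A variation $\dot z$ of $z$ in \eqref{Wz} corresponds to the field $|y|^2\dot z-2(\dot z\cdot y)y$. Also $W(z_i)=O(\e)$ and $\p_\varpi(W(z_i))=O(\e|\varpi_i|)$. Therefore
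\begin{equation}\label{decay}
\begin{gathered}
|X_i|+r_i|\nabla X_i|\le C|\varpi_i|\,r_i^2/\e,\\
|W_i|\le C\e^{3/2}(r_i^{-2}+r_i^{-1}),\qquad |\p_\varpi W_i|\le C|\varpi_i|\,\e^{3/2}(r_i^{-2}+r_i^{-1}).
\end{gathered}
\end{equation}

Finally, let $D(x)=\min(x^1,k-x^1)$ and
\[
\cT=\{D(x)>\tfrac1{10},\ |x'|<c_0D(x)\},\qquad \cT'=\{D(x)>\tfrac1{20},\ |x'|<2c_0D(x)\}.
\]
We fix $c_0$ so small that $\cT'\subset\tilde\Omega$ and $\dist(x,\p\tilde\Omega)\ge cD(x)$ on $\cT'$. By \eqref{vi}, there are balls $B_i$ centered at $x_i$, of a fixed small radius, such that the balls $3B_i$ are disjoint and lie in $\cT$.

\section{Estimates for the projected problem}

Let $\frac1{4\pi}G$ be the Dirichlet Green function of $-\Delta-\e$ in $\tilde\Omega$, and let $\cG$ be the corresponding operator. Let $\cN$ be the Newtonian potential. Write
\[
G(x,y)=\Gamma(x-y)-H(x,y),\qquad \Gamma(x)=\frac{\cos(\sqrt\e|x|)}{|x|}=\frac1{|x|}+J(x).
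\]
For $|x|\le Ck$ we have
\begin{equation}\label{J}
J(x)=-\tfrac\e2|x|+O(\e^2|x|^3),\qquad|\nabla^mJ(x)|\le C\e|x|^{1-m}.
\end{equation}
Put $G_{ij}=G$ for $i\ne j$, and $G_{ii}=-H$. By Proposition~\ref{propG} and interior estimates, every derivative of $G_{ij}$ is $O((1+|i-j|)^{-1})$ on $2B_i\times2B_j$.

Let $\phi_1,\dots,\phi_{n_0}$ be a basis of the kernel in Theorem~\ref{thmMW}. Choose $Y_1,\dots,Y_{n_0}\in C_c^\infty(\R^3\setminus Z)$ with $\int Y_l\phi_m=\delta_{lm}$, and set $Y_{il}=|\det g_i'|^{5/6}Y_l\circ g_i$. Then $Y_{il}=O(\e^{-5/2})$, and it is supported in $\{r_i\le C\e\}$. Let $\chi_i=\chi(\cdot-x_i)$ be a smooth cutoff, supported in $B_i$ and equal to $1$ on $\frac12B_i$. Put $\bar W=\sum\chi_iW_i$.

\begin{Proposition}\label{propR}
For large $k$, there are $u=\bar W+\psi$ and constants $c_{il}$, depending smoothly on the parameters, such that
\begin{equation}\label{proj}
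-\Delta u-\e u=f:=u^5+\sum c_{il}Y_{il}\ \text{ in }\tilde\Omega,\qquad u=0\ \text{ on }\p\tilde\Omega,\qquad\int Y_{il}\psi=0,
\end{equation}
with $\|\psi\|_\infty\lesssim\e^{3/2}$ and $c_{il}=\tO(\e^2)$. The reduced energy $\Phi=I(u)$ satisfies
\begin{equation}\label{dPhi}
\p_\varpi\Phi=\sum_i\int_{B_i}(f-u^5)A_iu .
\end{equation}
At a critical point of $\Phi$, all the $c_{il}$ vanish.
\end{Proposition}

\begin{proof}
Put $c_{il}=\mu_i^{1/2}\hat c_{il}$. On $L^\infty(\tilde\Omega)\times\R^{n_0k}$, with the sup norm, consider
\[
\mathbf L(\psi,\hat c)=\Bigl(\psi-\cG\bigl(5\bar W^4\psi+\textstyle\sum c_{il}Y_{il}\bigr),\ \bigl(\mu_i^{-1/2}\int Y_{il}\psi\bigr)_{i,l}\Bigr).
\]
Then \eqref{proj} reads $\mathbf L(\psi,\hat c)=(\mathcal E+\cG N(\psi),0)$, where
\[
\mathcal E=\cG(\bar W^5)-\bar W,\qquad N(\psi)=(\bar W+\psi)^5-\bar W^5-5\bar W^4\psi .
\]

We first invert $\mathbf L$. Consider the analogous operator on $L^\infty(\R^3)\times\R^{n_0}$ for the single bubble $W_z$, with $\cN$ in place of $\cG$. It is a compact perturbation of the identity. If $(\phi,\hat c)$ is in its kernel, then $\phi\in D^{1,2}$. Testing the equation with the kernel of $-\Delta-5W_z^4$ gives $\hat c=0$, and then the orthogonality conditions give $\phi=0$. By continuity in $z$, the inverse is bounded uniformly for $z$ near $Z$.

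Cutting off $W_z$ at distance of order $1/\e$ changes this operator by $O(\e^2)$. After scaling, the sources are then supported in $B_i$. We thus get a uniformly invertible operator on $L^\infty(B_i)\times\R^{n_0}$. Let $\mathbf L^0$ be the direct sum of these operators and of the identity outside $\bigcup B_i$. For $(\psi,\hat c)$ of norm one, the source in $B_j$ is $O(\e^2r_j^{-4})$. Its potential under $\cG$ is $O(\e/|x-x_j|)$ outside $B_j$, and differs by $O(\e)$ from its Newtonian potential in $B_j$. Hence $\|\mathbf L-\mathbf L^0\|\le C\e\log k$, and $\|\mathbf L^{-1}\|\le C$.

Next, let $F_j=(\chi_jW_j)^5$. By \eqref{mom} and \eqref{decay},
\[
\Bigl|\int F_j\Bigr|+\int|x-x_j|\,|F_j|\le C\e^{3/2}.
\]
So $\cG F_j=O(\e^{3/2}/|x-x_j|)$ outside $2B_j$. In $2B_j$, the kernel $G-|x-y|^{-1}$ is Lipschitz and $\cN F_j=W_j+O(\e^{15/2})$. Thus $\cG F_j-\chi_jW_j=O(\e^{3/2})$ there. It follows that $\|\mathcal E\|_\infty\le C\e^{3/2}\log k$.

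Moreover,
\[
\int|G(x,y)|\,|\bar W(y)|^3dy=O(\e^{1/2}),\qquad\int|G(x,y)|\,dy=O(k^2).
\]
Hence $\cG N$ has Lipschitz constant $\tO(\e^2)$ on the ball $\|\psi\|_\infty\le\e^{3/2}\log^2k$. The contraction principle gives the solution and its bounds. Smooth dependence follows from the implicit function theorem in $C(\overline\Omega)$, in the original variables.

The constraints say that $\int Y_l\,(g_i^*)^{-1}u=\int Y_lW$, which is constant. Differentiating, we find $\int Y_{il}\p_\varpi u=\int Y_{il}A_iu$. Since $\p_\varpi\Phi=\sum c_{il}\int Y_{il}\p_\varpi u$, this proves \eqref{dPhi}. At a critical point, \eqref{onto} now gives
\[
\sum_lc_{il}\int Y_lA_X\bigl(W+(g_i^*)^{-1}\psi\bigr)=0
\]
for every $i$ and every $X$. On the supports of the $Y_l$ we have $(g_i^*)^{-1}\psi=\tO(\e^2)$. Taking $A_XW=\phi_m$ and integrating by parts, we get $c_{im}=\tO(\e^2\max_l|c_{il}|)$. So all the $c_{il}$ vanish.
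\end{proof}

Let $P_i=q_i+d_i\cdot\nabla$. In the expression $P_iP_jh(x_i,x_j)$, the operator $P_i$ acts on the first variable and $P_j$ on the second. Define
\begin{equation}\label{Psi}
\Psi=-\frac12\sum_{i,j=1}^kP_iP_jG_{ij}(x_i,x_j)-3\zeta_3\sum_{i=1}^k\frac{\kappa(\bar z_i)}{\kappa_0}|d_i|^{4/3}.
\end{equation}

\begin{Proposition}\label{propE}
We have $\Phi=kE_0+4\pi\delta^2(\Psi+\mathcal R)$, where
\[
\mathcal R=\tO(k^{-1}),\qquad \p_{\dot w}\mathcal R=\tO(k^{-1}\|\dot w\|_\infty)\quad\text{for }\dot w\in\cX .
\]
The gradient of $\mathcal R$ with respect to any one label is $\tO(k^{-2})$.
\end{Proposition}

\begin{proof}
Let $f_i=f1_{B_i}$ and $f_0=f-\sum_{i\ge1} f_i$. Proposition~\ref{propR} and \eqref{decay} give
\begin{equation}\label{fi}
|f_i-W_i^5|\lesssim\e^{15/2}r_i^{-8}\ \text{ in }B_i,\qquad|f_0|\lesssim\e^{15/2}.
\end{equation}
By Taylor's formula and \eqref{mom}, for $h\in C^2(\overline{B_i})$,
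\begin{equation}\label{m1}
\int f_ih=4\pi\delta P_ih(x_i)+\tO\bigl(\e^{5/2}\|h\|_{C^2}\bigr).
\end{equation}
On $B_i$ we write $u=\cN f_i+h_i^0+h_i+\cG f_0$, where
\[
h_i^0=\frac1{4\pi}J*f_i,\qquad h_i=\frac1{4\pi}\sum_{j=1}^k\int G_{ij}(\cdot,y)f_j(y)\,dy .
\]
From \eqref{m1},
\begin{equation}\label{hi}
h_i=\delta\sum_jP_jG_{ij}(\cdot,x_j)+\tO(\e^{5/2})=\tO(\e^{3/2})\quad\text{in }C^2(\overline{B_i}).
\end{equation}

{\it Step 1. Negligible terms in \eqref{dPhi}.} Let $\varpi$ fix the chord. By \eqref{vi} and \eqref{decay}, $\|X_i\|_{C^1(B_i)}\le C\e^{-1}m_i$, where $m_i=|\varpi_i|+\|\dot v_i\|/k$. Since $u^5A_iu=\frac16\dv(u^6X_i)$, the integral of this term is $\tO(\e^8m_i)$. Since $\|f_i\|_1=O(\e^{1/2})$ and $\|\cG f_0\|_{C^1(B_i)}\lesssim k^2\e^{15/2}$, the contribution of $\cG f_0$ is $\tO(\e^6m_i)$. Finally, $A_i$ acting on $x$ plus $A_i$ acting on $y$ annihilates $|x-y|^{-1}$, so $\int f_iA_i\cN f_i=0$. It remains to compute $\sum_i\int f_iA_i(h_i^0+h_i)$.

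{\it Step 2. Variations with fixed centers.} We may normalize $|\varpi_i|=1$. By \eqref{decay} and \eqref{fi}, replacing $f_i$ by $W_i^5$ in $\int f_iA_ih_i$ costs $\tO(\e^{5/2}\|h_i\|_{C^1})$. Integration by parts gives
\begin{equation}\label{ibp}
\int_{B_i}W_i^5A_ih=-\int_{B_i}h\,\p_\varpi(W_i^5)+O(\e^{13/2}\|h\|_\infty).
\end{equation}
Now use Taylor's formula, the derivative of \eqref{mom}, and \eqref{hi}. We obtain
\[
\int f_iA_ih_i=-4\pi\delta^2\sum_j(\p_\varpi P_i)P_jG_{ij}(x_i,x_j)+\tO(\e^4).
\]
Summed over $i$, the main terms give the derivative of $4\pi\delta^2$ times the first term of \eqref{Psi}.

For the self-interaction, let $\hat h_i=-\frac\e{8\pi}\int_{\R^3}|\cdot-y|\,W_i^5(y)\,dy$. By \eqref{J} and \eqref{fi}, in $B_i$,
\[
|h_i^0|+r_i|\nabla h_i^0|\lesssim\e^{3/2}r_i,\qquad|h_i^0-\hat h_i|\lesssim\e^{7/2}r_i+\e^{5/2}r_i^3 .
\]
Together with \eqref{decay}, \eqref{fi} and \eqref{ibp}, this yields
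\[
\int f_iA_ih_i^0=-\int_{\R^3}\hat h_i\,\p_\varpi(W_i^5)+\tO(\e^5)=-\p_\varpi\Bigl(\frac\e2\mu_i^2\Theta(z_i)\Bigr)+\tO(\e^5).
\]
By the choice of $\delta$,
\begin{equation}\label{gain}
\frac\e2\mu_i^2\Theta(z_i)=4\pi\delta^2\cdot3\zeta_3\frac{\kappa(z_i)}{\kappa_0}|d_i|^{4/3}.
\end{equation}
Also $\kappa(z_i)-\kappa(\bar z_i)$ is $O(\e)$ in $C^1$. We conclude that $\p_\varpi\mathcal R=\tO(\e\sum_i|\varpi_i|)$. This proves the assertions for the labels, and for the variations of $q$ and $d$.

{\it Step 3. Variations of the centers.} Here $A_i=-\dot v_i\cdot\nabla$, and $\int f_iA_ih_i^0=0$ because $J$ is even. By the symmetry of $\Gamma$, the sum $4\pi\sum_i\int f_iA_ih_i$ equals
\[
-\frac12\sum_{i\ne j}\iint f_i(x)f_j(y)\,(\dot v_i-\dot v_j)\cdot\nabla\Gamma(x-y)
+\sum_{i,j}\iint f_i(x)f_j(y)\,\dot v_i\cdot\nabla_xH(x,y).
\]
By \eqref{vi} and \eqref{GH}, the two kernels and all their derivatives are respectively $O(\|\dot w\|_\infty/|i-j|)$ and $O(\|\dot w\|_\infty/D_j)$. Apply \eqref{m1} in both variables. The main terms give the derivative of $4\pi\delta^2\Psi$, and the errors add up to $\tO(k\e^4\|\dot w\|_\infty)$. This is the required bound.

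{\it Step 4. The value of $\Phi$.} Let $F=\bar W^5$ and $e=f-F$. Then $\|e\|_1\lesssim k\e^{5/2}$, $\cG F=\bar W+\mathcal E$ and $\cG e=\psi-\mathcal E$. Hence
\begin{align*}
\int fu&=\int\bar W^6+2\int F\psi-\int F\mathcal E+\int e(\psi-\mathcal E),\\
\int u^6&=\int\bar W^6+6\int F\psi+\tO(k\e^4).
\end{align*}
So $\Phi=\frac12\int fu-\frac16\int u^6=kE_0-\frac12\int F\mathcal E+\tO(k\e^4)$. The functions $F_i$ also satisfy \eqref{fi}. On $B_i$, we may therefore write $\mathcal E$ as the sum of $\cN F_i-\chi_iW_i$ and of the analogues of $h_i^0$ and $h_i$. The first term contributes $O(\e^8)$ to $\int F_i\mathcal E$. For the other two we use \eqref{m1}, \eqref{hi}, the bound for $h_i^0-\hat h_i$, and \eqref{gain}. This gives $-\frac12\int F\mathcal E=4\pi\delta^2\Psi+\tO(k\e^4)$.
\end{proof}

\section{Estimates on the chain}

Let $\theta_*\in(\pi/4,\pi/2)$ be the number in Proposition~\ref{propS}. From now on we assume
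\begin{equation}\label{gap}
\dist(k\theta_*/\pi,\Z)\ge\tfrac18 .
\end{equation}
At least one of any two consecutive integers satisfies \eqref{gap}. The aim of this section is the following result.

\begin{Proposition}\label{propC}
The space $\cX$ has a Euclidean norm $\|\cdot\|_*$ with $\|w\|_\infty\lesssim\|w\|_*$, and an orthogonal splitting $\cX=\cX^+\oplus\cX^-$ into nonzero subspaces, both independent of the chord and the labels, such that for $w=w^++w^-$ with $\|w\|_*\le2\rho$,
\[
\Psi=-\zeta_3k+\tO(\nu),\qquad \p_{w^\pm}\Psi=\pm2\|w^\pm\|_*^2+o(\rho^2).
\]
\end{Proposition}

We compare $\Psi$ with the energy of a chain between two parallel walls. For $y^*=(-y^1,y')$, let
\[
G_0(x,y)=\sum_{n\in\Z}\Bigl(\frac1{|x-y-2nke_1|}-\frac1{|x-y^*-2nke_1|}\Bigr).
\]
Let $\Psi_0(w)$ be given by \eqref{Psi}, with $G_{ij}$ replaced by $G_0-\delta_{ij}|x-y|^{-1}$ and $\kappa(\bar z_i)$ by $\kappa_0$. The image multipoles are exactly those of the periodic extension in Section~2. Thus
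\begin{equation}\label{Psi0}
\Psi_0=\frac12\sum_{i=1}^{2k}\Bigl(\sum_{n\ge1}\mathcal U_{i,i+n}-3\zeta_3|d_i|^{4/3}\Bigr),
\end{equation}
where, with $j=i+n$ and $r=x_j-x_i$,
\[
\mathcal U_{ij}=-\frac{q_iq_j}{|r|}+\frac{(q_id_j-q_jd_i)\cdot r}{|r|^3}+\frac{3(d_i\cdot r)(d_j\cdot r)-|r|^2d_i\cdot d_j}{|r|^5}.
\]
We have $r=n(e_1+p)$, where $p=p_{i,n}=\frac1n(\sigma_i+\dots+\sigma_{j-1})$. Since $\sigma$ has mean zero,
\begin{equation}\label{pn}
\|p_{\cdot,n}\|_s\le\min(1,2k/n)\,\|\sigma\|_s,\qquad s=2,\infty .
\end{equation}
The series $\sum_n q_j/n$ converges because $q$ has mean zero. All the other terms in the expansion of \eqref{Psi0} converge absolutely.

The constant term of $\Psi_0$ is $-\zeta_3k$. The linear term vanishes, since the sums over $i$ of $q_i-q_j$ and of $p$ are zero, and $\sum_{i,n}2(\alpha_i+\alpha_j)n^{-3}=4\zeta_3\sum_i\alpha_i$. The quadratic term is $\cQ=\cQ_\parallel+\cQ_\perp$, with
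\begin{align*}
\cQ_\parallel&=\frac12\sum_{i,n}\Bigl(-\frac{q_iq_j}n+\frac{q_i\alpha_j-\alpha_iq_j+2(q_j-q_i)p^1}{n^2}\\
&\qquad\qquad+\frac{2\alpha_i\alpha_j-6(\alpha_i+\alpha_j)p^1+12(p^1)^2}{n^3}\Bigr)-\frac{\zeta_3}3\sum_i\alpha_i^2,\\
\cQ_\perp&=\frac12\sum_{i,n}\frac{3(t_i+t_j)\cdot p'-6|p'|^2-t_i\cdot t_j-|t_i|^2-|t_j|^2}{n^3}.
\end{align*}
The numerator in $\cQ_\perp$ equals
\[
-6\bigl|p'-\tfrac14(t_i+t_j)\bigr|^2-\tfrac38|t_i+t_j|^2-\tfrac14|t_i-t_j|^2 .
\]
Keeping only $n=1$, we get $\cQ_\perp\le-c\|w_\perp\|_2^2$, where $w_\perp=(t,\sigma')$.

The remaining components of $w$ are sums of the modes
\[
q_i=\hat q\sin\theta(i-\tfrac12),\qquad\alpha_i=\hat\alpha\cos\theta(i-\tfrac12),\qquad\sigma_i^1=\hat\sigma\cos\theta i,
\]
with $\theta=\theta_m=m\pi/k$, $0\le m\le k$. Only $\hat\alpha$ occurs for $m=0$, and only $\hat q,\hat\sigma$ occur for $m=k$. Write $\hat w_m=(\hat q_m,\hat\alpha_m,\hat\sigma_m)$. Different modes are orthogonal, both in $\ell^2$ and for $\cQ$. For $m=0$ we have $\cQ=\frac43\zeta_3\|w\|_2^2$. For $m\ge1$ we have $\xi_i=\hat\xi\sin\theta(i-\frac12)$ with $\hat\sigma=2\hat\xi\sin\frac\theta2$. Averaging over $i$ shows that
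\[
\frac{\cQ}{\|w\|_2^2}=\frac{\mathcal A_\theta(\hat q,\hat\alpha,\hat\xi)}{|\hat w_m|^2},
\]
where $\mathcal A_\theta$ is the form \eqref{symb}.

Let $\mathsf Q$ be the symmetric operator on $(\cX,\|\cdot\|_2)$ which represents $\cQ$. Define $\|w\|_*^2=\langle|\mathsf Q|w,w\rangle$, and let $\cX^\pm$ be the positive and negative spectral subspaces of $\mathsf Q$. By Proposition~\ref{propS},
\begin{equation}\label{norm}
C\|w\|_*^2\ge\|w_\perp\|_2^2+k\sum_m|\theta_m-\theta_*|\,|\hat w_m|^2+k\sum_{0<\theta_m\le1/2}|\log\theta_m|\,\hat q_m^2 .
\end{equation}
By \eqref{gap}, $|\theta_m-\theta_*|\ge c/k$ for all $m$. So $\|\cdot\|_*$ is a norm, and $\p_{w^\pm}\cQ=\pm2\|w^\pm\|_*^2$.

We use two decompositions. Write $w=w^{\rm r}+w^{\rm o}$, where $w^{\rm r}$ consists of the modes above with $|\theta_m-\theta_*|\le\theta_*/10$. Write $q=q^\flat+q^\sharp$, where $q^\flat$ consists of the modes with $\theta_m\le k^{-1/10}$. Let $[q]=\max_{n\le k}|q_1+\dots+q_n|$.

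\begin{Lemma}\label{lemN}
If $\|w\|_*\le1$, then
\begin{gather*}
\|w^{\rm r}\|_\infty+\|w^{\rm o}\|_\infty\lesssim1,\qquad\|w^{\rm o}\|_2\le C,\qquad\|w^{\rm r}\|_2\le Ck^{1/2},\\
\|q^\flat\|_2^2\le C/\log k,\qquad[q^\flat]\le Ck^{1/2},\qquad[q^\sharp]\le Ck^{1/20}.
\end{gather*}
\end{Lemma}

\begin{proof}
The $\ell^2$ bounds follow directly from \eqref{norm} and \eqref{gap}. By the Cauchy--Schwarz inequality,
\[
\Bigl(\sum_m|\hat w_m|\Bigr)^2\le C\sum_m\frac1{k|\theta_m-\theta_*|}\le C\log k,
\]
which gives the $\ell^\infty$ bounds. The partial sums of the $m$-th mode of $q$ are $O(|\hat q_m|/\theta_m)$. For $\pi/k\le s\le1/2$,
\[
\Bigl(\sum_{\theta_m\ge s}\frac{|\hat q_m|}{\theta_m}\Bigr)^2\le C\sum_{\theta_m\ge s}\frac1{k\theta_m^2|\theta_m-\theta_*|}\le C(s^{-1}+\log k).
\]
Take $s=\pi/k$ and $s=k^{-1/10}$.
\end{proof}

\begin{Lemma}\label{lemNL}
Let $\mathcal R_0=\Psi_0+\zeta_3k-\cQ$. If $\|w\|_*,\|\dot w\|_*\le2\rho$, then $|\mathcal R_0|+|\p_{\dot w}\mathcal R_0|=o(\rho^2)$.
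\end{Lemma}

\begin{proof}
Expand \eqref{Psi0} by Taylor's formula. The terms of order at least three which come from $q_iq_j/|r|$ contain a factor $p$. By \eqref{pn}, summing them over $n$ costs only a factor $\log k$. The other terms carry a summable factor $n^{-2}$ or $n^{-3}$, or do not involve $n$. Hence $\mathcal R_0=\mathsf T(w,w,w)+\mathcal R_1$, where $\mathsf T$ is a symmetric trilinear form and
\begin{gather*}
|\mathsf T(w_1,w_2,w_3)|\lesssim\|w_1\|_\infty\|w_2\|_2\|w_3\|_2,\\
|\mathcal R_1|+|\p_{\dot w}\mathcal R_1|\lesssim\|w\|_\infty^2\|w\|_2\bigl(\|w\|_2+\|\dot w\|_2\bigr)\lesssim k\rho^4 .
\end{gather*}
The form $\mathsf T$ is the restriction of a translation invariant form on $2k$-periodic sequences. So it vanishes on three modes unless a signed sum of their frequencies lies in $2\pi\Z$. For three frequencies within $\theta_*/10$ of $\theta_*$, any signed sum has absolute value in $[0.7\theta_*,3.3\theta_*]\subset(0,2\pi)$. Therefore $\mathsf T(w^{\rm r},w^{\rm r},\dot w^{\rm r})=0$.

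Every other term in the expansion of $\mathsf T(w,w,\dot w)$ has a factor $w^{\rm o}$ or $\dot w^{\rm o}$, which we estimate in $\ell^2$. Lemma~\ref{lemN} gives $\mathsf T(w,w,\dot w)=\tO(k^{1/2}\rho^3)$. Since $\rho=k^{-3/4}$, the lemma follows.
\end{proof}

\begin{Lemma}\label{lemD}
If $\|w\|_*,\|\dot w\|_*\le2\rho$, then $\Psi-\Psi_0=\tO(\nu)$ and $\p_{\dot w}(\Psi-\Psi_0)=o(\rho^2)$.
\end{Lemma}

\begin{proof}
Since $0\le\kappa(\bar z_i)-\kappa_0\le\nu/k$, the labels contribute $O(\nu)$ to the value and $\tO(\nu\rho)$ to the derivative. Let $K=G-G_0-J(x-y)$, as in Proposition~\ref{propG}. Put $K_{ij}=K+J(x-y)$ for $i\ne j$, and $K_{ii}=K$. The rest of $\Psi-\Psi_0$ is
\[
-\frac12\sum_{i,j}q_iq_j\mathsf a_{ij}-\sum_iq_i\mathsf b_i-\frac12\mathsf c,
\]
where, with the kernels evaluated at $(x_i,x_j)$,
\[
\mathsf a_{ij}=K_{ij},\qquad\mathsf b_i=\sum_jd_j\cdot\nabla_yK_{ij},\qquad\mathsf c=\sum_{i,j}(d_i\cdot\nabla_x)(d_j\cdot\nabla_y)K_{ij}.
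\]

Let $\Delta_i$ be the forward difference in $i$. By \eqref{J} and \eqref{K1},
\begin{gather*}
|\mathsf a_{ij}|\lesssim\nu,\qquad|\Delta_i\mathsf a_{ij}|\lesssim\frac\nu{D_i},\qquad|\Delta_i\Delta_j\mathsf a_{ij}|\lesssim\frac\nu{D_iD_j}+\frac\e{1+|i-j|},\\
|\mathsf b_i|\lesssim\nu,\qquad|\Delta_i\mathsf b_i|\lesssim\frac\nu{D_i},\qquad|\mathsf c|\lesssim\nu .
\end{gather*}
The derivatives $\dot{\mathsf a},\dot{\mathsf b},\dot{\mathsf c}$ along $\dot w$ obey the same bounds multiplied by $\|\dot w\|_\infty$. To see this, apply \eqref{vi} to $\dot v$. Each extra derivative of $K$ gains a factor $1/D_i$ or $1/D_j$. Each extra derivative of $J$ gains a factor $1/|i-j|$ and is multiplied by $\dot v_i-\dot v_j$.

Summation by parts now gives, for any sequences $q,\tilde q$,
\begin{equation}\label{abel}
\Bigl|\sum q_i\tilde q_j\mathsf a_{ij}\Bigr|\lesssim\nu[q][\tilde q],\qquad\Bigl|\sum q_i\mathsf b_i\Bigr|\lesssim\nu[q].
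\end{equation}
The same holds for $\dot{\mathsf a}$ and $\dot{\mathsf b}$, with an extra factor $\rho$. By integration along the segment from $0$ to $w$, it also holds for $\mathsf b-\mathsf b^0$ with an extra factor $\rho$, where $\mathsf b^0$ is the value of $\mathsf b$ at $w=0$.

Since $[q],[\dot q]\le Ck^{1/2}\rho$, the estimate for the value follows. In the derivative, the terms containing $\dot{\mathsf a}$, $\dot{\mathsf b}$, $\mathsf b-\mathsf b^0$ or $\dot{\mathsf c}$ are
\[
\tO\bigl(\nu k\rho^3+\nu k^{1/2}\rho^2+\nu\rho\bigr)=o(\rho^2).
\]
Two terms remain.

The first is $\sum\dot q_iq_j\mathsf a_{ij}$. By \eqref{J} and \eqref{K4}, $\sum_j|\mathsf a_{ij}|\le C$, so $\mathsf a$ is bounded on $\ell^2$. Hence the part with $\dot q^\flat$ and $q^\flat$ is $O(\rho^2/\log k)$. By \eqref{abel} and Lemma~\ref{lemN}, the other parts are $\tO(\nu k^{11/20}\rho^2)=o(\rho^2)$.

The second is $\sum\dot q_i\mathsf b_i^0$. Fix $i$, and let
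\[
\varphi(s)=K(x_i,se_1)+J(x_i-se_1),\qquad x_i=(i-\tfrac12)e_1 .
\]
Then $\mathsf b^0_i=\sum_j\varphi'(j-\frac12)$, where at $j=i$ we take the mean of the one-sided derivatives. For $2\le j\le k-1$, compare $\varphi'(j-\frac12)$ with $\varphi(j)-\varphi(j-1)$. The two agree for the term $-\frac\e2|s-i+\frac12|$ of $\varphi$. By \eqref{K2}, the rest of $\varphi$ has third derivative $O(\nu D_i^{-1}D_j^{-2}+\e^2)$ on $[j-1,j]$. Therefore
\[
|\mathsf b_i^0|\le|\varphi(1)|+|\varphi(k-1)|+|\varphi'(\tfrac12)|+|\varphi'(k-\tfrac12)|+\frac{C\nu}{D_i}\le\frac{C\nu}{D_i},
\]
by \eqref{K2} and \eqref{K3}. So $\sum\dot q_i\mathsf b_i^0=\tO(\nu\rho)=o(\rho^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propC}]
The space $\cX^+$ contains the mode $m=0$, and $\cX^-$ contains the components $w_\perp$. The estimates follow from Lemmas~\ref{lemN}, \ref{lemNL} and \ref{lemD}, since $|\cQ(w)|\le4\rho^2\le\nu$.
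\end{proof}

\section{Existence of infinitely many solutions}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $k$ be large and satisfy \eqref{gap}. Put $\mathbb B^\pm=\{w\in\cX^\pm:\|w\|_*\le\rho\}$ and
\[
\mathcal P=\mathcal B\times\mathbb B^+\times\mathbb B^-\times\mathcal L^k .
\]
The function $\Phi$ is smooth in a neighborhood of this compact set. We use a product metric, which is given by $\|\cdot\|_*$ on $\cX$ and makes the projection of $\mathcal L$ to $\Sigma$ a Riemannian submersion. Propositions~\ref{propE} and \ref{propC} give the following three facts on $\mathcal P$.

\begin{itemize}
\item[(i)] With $E_1=4\pi\zeta_3\bigl(\kappa_0/(24\pi\zeta_3)\bigr)^3$,
\[
\Phi=kE_0-E_1\lambda^3\ell^6k^{-5}\bigl(1+\tO(\nu/k)\bigr).
\]
\item[(ii)] If $\|w^\pm\|_*=\rho$, then $\pm\p_{w^\pm}\Phi>0$. Indeed, $\p_{w^\pm}\mathcal R=\tO(\rho/k)=o(\rho^2)$.
\item[(iii)] If $\bar z_i\in\p\Lambda_{\nu/k}$, then $\kappa(\bar z_i)$ is strictly increasing along $-\nabla\Phi$. Indeed, the $i$-th label component of $-\nabla\Phi/(4\pi\delta^2)$ is
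\[
3\zeta_3\kappa_0^{-1}|d_i|^{4/3}\nabla_\Sigma\kappa+\tO(k^{-2}),
\]
and $|\nabla_\Sigma\kappa|\ge\nu/k=k^{-19/10}$ by Lemma~\ref{lemk}.
\end{itemize}

Suppose that $\Phi$ has no critical point in $\mathcal P$. Then every gradient trajectory leaves $\mathcal P$ in finite time, in both directions. Fix $\beta_*\in\mathcal B$ of length $\ell_*$.

Assume first that $\ell_*$ is the maximum in (H). Let $\mathcal M=\mathbb B^-\times\mathcal L^k$. Start the flow of $-\nabla\Phi$ from the points with chord $\beta_*$, with $w^+=0$, and with an arbitrary component in $\mathcal M$. Since $\Phi$ decreases, (i) shows that $\ell_*-\ell\lesssim\nu/k$ as long as the trajectory is in $\mathcal P$. As $\nu/k=k^{-1/10}\nu^2$, the trajectory cannot reach $\p\mathcal B$. By (ii), it cannot leave through $\p\mathbb B^+$. Hence its $\mathcal M$-component reaches $\p\mathcal M$. By (ii) and (iii), the flow points strictly outward on every face of $\p\mathcal M$. So the first time at which $\p\mathcal M$ is reached depends continuously on the starting point. The $\mathcal M$-component at that time defines a retraction of $\mathcal M$ onto $\p\mathcal M$. This is impossible. Indeed, $\mathcal M$ is a compact manifold with nonempty boundary, and the mod~$2$ fundamental class of $\p\mathcal M$ vanishes in $\mathcal M$.

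If $\ell_*$ is the minimum in (H), use the flow of $+\nabla\Phi$ and $\mathcal M=\mathbb B^+$. Start with the chord $\beta_*$, with $w^-=0$, and with fixed labels. By (i), $\p\mathcal B$ is again never reached. By (ii) and (iii), the flow points inward on the boundaries of $\mathbb B^-$ and $\mathcal L^k$, and outward on $\p\mathbb B^+$. We obtain a retraction of $\mathbb B^+$ onto its boundary, again a contradiction.

Thus $\Phi$ has a critical point in $\mathcal P$. By Proposition~\ref{propR}, it gives a solution $u_k$ of \eqref{P}, whose energy is given by (i). The solution changes sign, because $W_1$ takes positive and negative values of order $\e^{-1/2}$ in $\frac12B_1$, while $\psi=\tO(\e^{3/2})$. In the original variables, the bubbles have size $\mu_i\ell/k$ and spacing $(1+\tO(\rho))\ell/k$, and the remainder is $\tO(k^{-5/2})$. This completes the proof of Theorem~\ref{thm2}, and hence of Theorem~\ref{thm1}.
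\end{proof}

\appendix

\section{Estimates for the Green function}

\begin{Proposition}\label{propG}
We have $|G(x,y)|\le C/|x-y|$ for $x,y\in\tilde\Omega$. On $\cT\times\cT$,
\begin{equation}\label{GH}
|\nabla_x^m\nabla_y^nH|\le CD(x)^{-m}D(y)^{-1-n},
\end{equation}
and the smooth symmetric function $K(x,y)=G(x,y)-G_0(x,y)-J(x-y)$ satisfies
\begin{align}
|\nabla_x^m\nabla_y^nK|&\le C\nu D(x)^{-m}D(y)^{-n},\label{K1}\\
|\nabla_y^nK|&\le C\nu D(x)^{-1}D(y)^{1-n}\qquad(n\ge1),\label{K2}\\
|K(x,y)+J(x-y)|&\le C\nu D(y)/D(x),\label{K3}\\
|K|&\le \frac Ck+\frac{C\nu}{D(x)+D(y)}.\label{K4}
\end{align}
\end{Proposition}

\begin{proof}
Since $\lambda$ is not an eigenvalue, the Green function of $-\Delta-\lambda$ in $\Omega$ is $O(|x-y|^{-1})$. Also, solutions of $-\Delta h=\lambda h$ satisfy $\|h\|_{L^\infty(\Omega)}\le C\|h\|_{L^\infty(\p\Omega)}$. Both statements are invariant under scaling. For $y\in\cT'$, the boundary values of $H(\cdot,y)$ are $O(1/D(y))$, so $|H|\le C/D(y)$. The function $H$ solves $-\Delta h=\e h$ in each variable, and $\e k^2\le C$. Interior estimates give \eqref{GH}.

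Let $c_1>0$ be small and fixed. If $D(y)\ge c_1k/2$, the bounds for $K=-H+|x-y|^{-1}-G_0$ follow from \eqref{GH} and the formula for $G_0$. The two ends of the chord play the same role, so we may assume $y\in\cT'$ and $y^1\le c_1k$.

The chord is normal to the boundary up to an angle $O(\nu)$. Hence
\[
|x^1|\le C\bigl(\nu|x|+|x|^2/k\bigr)\quad\text{on }\p\tilde\Omega .
\]
Moreover, $y^*$ lies outside $\tilde\Omega$. For $x\in\p\tilde\Omega$, both $|x-y|$ and $|x-y^*|$ are comparable to $|x|+y^1$. The function $R(x,y)=H(x,y)-\Gamma(x-y^*)$ solves $-\Delta h=\e h$ in each variable. Since $|x-y^*|^2-|x-y|^2=4x^1y^1$, for $x\in\p\tilde\Omega$ we have
\[
|R(x,y)|=|\Gamma(x-y)-\Gamma(x-y^*)|\le\frac{C|x^1|y^1}{(|x|+y^1)^3}\le\frac{C(\nu+y^1/k)}{|x-y^*|}.
\]
By the maximum principle, the harmonic function $R_0$ with the same boundary values obeys this last bound in all of $\tilde\Omega$. Also $R-R_0=\e\cG R_0=O((\nu+y^1/k)/k)$. So $R$ obeys the bound too. On $\cT'$ we have $|x-y^*|\ge D(x)+D(y)$. Interior estimates give, on $\cT$,
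\begin{equation}\label{Rb}
|\nabla_x^m\nabla_y^nR|\le C\,\frac{\nu+D(y)/k}{D(x)+D(y)}\,D(x)^{-m}D(y)^{-n}.
\end{equation}
Finally,
\[
K=-R-J(x-y^*)-G_1,\qquad G_1=G_0-\frac1{|x-y|}+\frac1{|x-y^*|}.
\]
The function $G_1$ is odd in $y^1$, and its derivatives of order $m$ are $O(k^{-1-m})$ for $|y^1|\le c_1k$. Note that $\nu+D(y)/k\le C\nu D(y)$ and $|J(x-y)-J(x-y^*)|\le C\e D(y)$. Now \eqref{K1}--\eqref{K4} follow from \eqref{Rb} and \eqref{J}.
\end{proof}

\section{The symbol of the chain}

For $0<\theta\le\pi$, let $L=\log(2\sin\frac\theta2)=-\sum_{n\ge1}n^{-1}\cos n\theta$, and
\[
U=\sum_{n\ge1}\frac{1-\cos n\theta}{n^3},\quad S=\sum_{n\ge1}\frac{\sin n\theta}{n^2},\quad V=\sum_{n\ge1}\frac{1-\cos n\theta}{n^5},\quad T=\sum_{n\ge1}\frac{\sin n\theta}{n^4}.
\]
The symbol is the quadratic form
\begin{equation}\label{symb}
\mathcal A_\theta(q,\alpha,\xi)=Lq^2-2Sq\alpha+4Uq\xi+\bigl(\tfrac43\zeta_3-2U\bigr)\alpha^2-12T\alpha\xi+24V\xi^2 .
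\end{equation}
Let $\mathsf A(\theta)$ be its matrix in the variables $\hat w=(q,\alpha,\sigma)$, where $\sigma=2\xi\sin\frac\theta2$. At $\theta=\pi$ the plane $\alpha=0$ is invariant under $\mathsf A$, since $S=T=0$ there.

\begin{Proposition}\label{propS}
There are $\theta_*\in(\pi/4,\pi/2)$ and $c>0$ such that
\[
\langle|\mathsf A(\theta)|\hat w,\hat w\rangle\ge c|\theta-\theta_*|\,|\hat w|^2\quad\text{for }0<\theta\le\pi,
\]
and $\langle|\mathsf A(\theta)|\hat w,\hat w\rangle\ge c|\log\theta|\,q^2$ for $0<\theta\le1/2$.
\end{Proposition}

\begin{proof}
We have
\[
U'=S,\quad S'=-L,\quad L'=\tfrac12\cot\tfrac\theta2,\quad V'=T,\quad T'=\zeta_3-U .
\]
Thus $S$ and $T$ are concave and positive on $(0,\pi)$, the functions $U$ and $V$ increase, and $S$ is largest at $\pi/3$. We use the values $\zeta_3=1.20205\ldots$ and
\begin{gather*}
S(\tfrac\pi3)=1.0149\ldots,\quad S(\tfrac\pi2)=0.9159\ldots,\quad T(\tfrac\pi3)=0.9158\ldots,\quad T(\tfrac\pi2)=0.9889\ldots,\\
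U(\tfrac\pi3)=\tfrac23\zeta_3,\quad U(\tfrac\pi2)=\tfrac{35}{32}\zeta_3=1.31474\ldots,\quad V(\tfrac\pi2)=\tfrac{527}{512}\zeta(5)=1.06730\ldots.
\end{gather*}
Minimizing \eqref{symb} in $\xi$ gives $(L-M)q^2-2Rq\alpha-N\alpha^2$, where
\[
M=\frac{U^2}{6V},\qquad R=S-\frac{UT}{2V},\qquad N=2U-\frac43\zeta_3+\frac{3T^2}{2V}.
\]
Integrating $TT'=(\zeta_3-U)V'$, we get
\begin{equation}\label{T2}
\tfrac12T^2=\zeta_3V-\int_0^\theta U\,dV .
\end{equation}
Hence $T^2\ge2(\zeta_3-U)V$ and $N\ge\frac53\zeta_3-U$. Combined with $N\ge2U-\frac43\zeta_3$, this gives $N\ge\frac23\zeta_3$. The determinant of \eqref{symb} is therefore $-24VN\mathsf f$, where
\[
\mathsf f=L-M+R^2/N .
\]
We show that $\mathsf f$ has exactly one zero, and that this zero is simple.

{\it Step 1. $\mathsf f>0$ on $[\pi/2,\pi]$.} Let $s=1-\cos\theta\in[1,2]$. Then $V\ge s$, $U\le s+0.405$ and $L=\frac12\log2s$. So
\[
\mathsf f\ge\frac12\log2s-\frac{(s+0.405)^2}{6s}.
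\]
The right side is positive at $s=1$, and it increases on $[1,2]$.

{\it Step 2. On $(0,\pi/2]$ we have $R\ge0$, $M<0.27$ and $N>2$.} The function $\theta S-U$ has derivative $-\theta L$. So it first increases and then decreases. It vanishes at $0$ and is positive at $\pi/2$, hence $U\le\theta S$. By concavity, $V\ge\theta T/2$. Thus $R\ge0$. Since $M'=UR/(3V)$, the function $M$ increases, and $M\le M(\pi/2)<0.27$. As $U/\sqrt V$ increases, $\int_0^\theta U\,dV\le\frac23UV$. Now \eqref{T2} gives $N\ge\frac53\zeta_3>2$.

{\it Step 3. Every zero of $\mathsf f$ lies in $(\pi/4,\pi/2)$, and $\mathsf f'>0$ there.} The number $\mathsf f$ is the critical value of $\mathcal A_\theta(1,\cdot,\cdot)$. The critical point has $\alpha=-s$, where now $s=R/N\ge0$. Differentiating in $\theta$ and completing the square in $\xi$, we find
\begin{equation}\label{fp}
\begin{split}
\mathsf f'&=L'-2Ls-2Ss^2+\bigl(4S+12(\zeta_3-U)s\bigr)\xi+24T\xi^2\\
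&\ge L'-2Ls-2Ss^2-\frac{\bigl(S+3(\zeta_3-U)s\bigr)^2}{6T}.
\end{split}
\end{equation}

Suppose that $\mathsf f(\theta)=0$ and $\theta\le\pi/3$. By concavity, $T\ge0.874\,\theta$ and $U\ge\theta S/2$. Also $V\le\zeta_3\theta^2/2$. Hence $R\le0.64\,S\le0.65$ and $s\le0.325$. Then $-L\le R^2/N\le0.212$, which forces $\theta>\pi/4$. In this range $\cos2\theta$ and $\cos3\theta$ are negative, so
\[
0<\zeta_3-U\le\cos\frac\pi4+\sum_{n\ge4}n^{-3}<0.75 .
\]
Since $L\le0$ and $\theta L'\ge0.906$, it follows from \eqref{fp} that
\[
\theta\mathsf f'\ge0.906-\frac{2\pi}3(1.015)(0.325)^2-\frac{(1.015+2.25\cdot0.325)^2}{6\cdot0.874}>0.09 .
\]

Suppose next that $\mathsf f(\theta)=0$ and $\pi/3\le\theta\le\pi/2$. Then
\[
0\le L=M-Ns^2\le0.27-2s^2,\qquad T\ge0.915,\qquad|\zeta_3-U|\le0.401 .
\]
We have $L'=(e^{-2L}-\frac14)^{1/2}\in[\frac12,\frac{\sqrt3}2]$. The derivative of this expression with respect to $L$ is $-L'-1/(4L')\ge-1.155$. So $L'\ge0.866-1.155L$, and \eqref{fp} gives
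\begin{align*}
\mathsf f'&\ge0.866-(1.155+2s)(0.27-2s^2)-2.03s^2-\frac{(1.015+1.203s)^2}{5.49}\\
&\ge0.36-s+4s^3>0.16 .
\end{align*}

{\it Step 4. Conclusion.} As $\theta\to0$, we have $\mathsf f\to-\infty$. By Steps 1 and 3, $\mathsf f$ has a unique zero $\theta_*$, which is simple and lies in $(\pi/4,\pi/2)$. This proves the proposition for $\theta$ in compact subsets of $(0,\pi]$.

As $\theta\to0$, the form $\mathcal A_\theta-Lq^2$ converges to $\zeta_3(\frac43\alpha^2-12\alpha\sigma+12\sigma^2)$, which is nondegenerate in $(\alpha,\sigma)$. So one eigenvalue of $\mathsf A(\theta)$ is $L+O(1)$, with eigenvector $(1,0,0)+O(1/|L|)$. The other two eigenvalues stay away from zero. This gives both inequalities for small $\theta$.
\end{proof}

\end{document}
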